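# Minimax Estimation of Optimal Transport Maps for Power Costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of the optimal transport map for the cost $|x-y|^p$ between two positive $(\alpha-1)$-Hölder densities on the $d$-dimensional torus. Nothing is assumed about the map itself. For $d\ge2$, $1<p<2$ and $1\le\alpha\le 2/(2-p)$, we show that the minimax $L^1$ risk is
$$n^{-\frac p2\cdot\frac{\alpha}{2(\alpha-1)+d}+o(1)},$$
and that plugin estimators attain it. At every level of smoothness, the problem is polynomially harder for $1<p<2$ than for the quadratic cost. The upper bound follows from a stability inequality which holds for all $p>1$, requires only bounded densities, and has a sharp exponent for $1<p<2$. The lower bound uses a nearly space-filling hypersurface to turn undetectable local perturbations into a much larger global circulation of mass. We also obtain root-$n$ confidence intervals for $W_p^p$, for every $p>1$ and in any dimension, when the densities are sufficiently smooth.

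## 1. Introduction

Optimal transport provides a canonical way of transforming one distribution into another. Once an exponent $p>1$ is chosen, the optimal transport map $T_0$ from $P$ to $Q$ is the solution of
$$\operatorname*{argmin}_{T:\;T_\#P=Q}\ \int |x-T(x)|^p\,dP(x).$$
We ask how well $T_0$ can be estimated from independent i.i.d. samples $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$.

The case $p=2$ is well understood. For $d\ge2$, set
$$\varepsilon_n=n^{-\frac{\alpha}{2(\alpha-1)+d}}.$$
Hütter and Rigollet (2021) showed that, up to logarithms, $\varepsilon_n$ is the minimax rate in $L^2(P)$ norm for $\alpha$-Hölder maps with strongly convex potentials. Manole, Balakrishnan, Niles-Weed and Wasserman (2024) showed that plugin estimators attain this rate. On the torus they only need positive $(\alpha-1)$-Hölder densities, because Caffarelli's theory then supplies the regularity of the map.

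Manole et al. close their paper by asking what happens when $p\ne2$. The regularity theory of Ma, Trudinger and Wang (2005) does not cover these costs, and when its structural condition fails, smooth positive densities can be joined by a discontinuous map (Loeper, 2009). It was therefore unclear even what to assume about $T_0$.

We show that no assumption on $T_0$ is needed, and that the rate depends on $p$. Fix $M,\gamma>1$. Let $\mathcal F_\alpha$ be the set of distributions on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ whose density satisfies $\gamma^{-1}\le f\le\gamma$ and, if $\alpha>1$, also $\|f\|_{\mathcal C^{\alpha-1}}\le M$. Define
$$\mathcal R_n=\inf_{\hat T}\ \sup_{P,Q\in\mathcal F_\alpha}\ \mathbb E\int d_{\mathbb T}\big(\hat T(x),T_0(x)\big)\,dP(x),$$
where the torus distance $d_{\mathbb T}$ also replaces $|x-y|$ in the cost.

**Theorem 1.** *Let $d\ge2$, $1<p<2$, $\alpha\ge1$ and $\eta>0$. For all large $n$,*
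$$n^{-\frac{\max\{p\alpha/2,\ \alpha-1\}}{2(\alpha-1)+d}-\eta}\ \lesssim\ \mathcal R_n\ \lesssim\ (\log n)^{3/2}\,n^{-\frac{p\alpha/2}{2(\alpha-1)+d}}.$$
*In particular, $\mathcal R_n=\varepsilon_n^{p/2}\,n^{o(1)}$ whenever $\alpha\le 2/(2-p)$.*

The range of matching exponents always contains $1\le\alpha\le2$, and it grows to all $\alpha\geq 1$ as $p\uparrow2$. For densities which are only bounded above and below, the rate is $n^{-p/(2d)+o(1)}$.

**Our Contributions.**

(i) In Section 3 we prove a stability bound for every $p>1$, on the torus and on arbitrary compact subsets of $\mathbb R^d$. Both marginals may be perturbed, and no smoothness or curvature is required. This gives the upper bound in Theorem 1.

(ii) In Section 4 we prove the lower bound, which is our main contribution. It is polynomially larger than $\varepsilon_n$ for every $\alpha$ and every $1<p<2$. Since it also bounds the $L^2(P)$ risk from below, the torus theorem of Manole et al. does not extend to any of these costs.

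(iii) In Section 5 we deduce a central limit theorem centered at $W_p^p(P,Q)$, for every $p>1$.

**Related Work.** For $p=2$, Balakrishnan and Manole (2025) extended the stability bounds of Manole et al. to two samples, assuming a bi-Lipschitz map. Without regularity of the map, Hölder stability in the target measure was proved by Delalande and Mérigot (2023), and OpenAI (2026) found the sharp exponent in $W_2$ for a uniform source on a convex body.

For other costs, Gallouët, Mérigot and Thibert (2022) proved stability under a strong $c$-concavity assumption. The closest work to our upper bound is that of Mischler and Trevisan (2024), who proved Hölder stability for all $p>1$ with a fixed log-concave source. They allow arbitrary targets and use different norms, so neither result implies the other.

Rates for estimating the *value* $W_p^p$ or $W_p$ are known (Manole and Niles-Weed, 2024; Kato and Wang, 2026). To our knowledge, no minimax rate was known for the *map* when $p\ne2$ and $d\ge2$.

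We borrow three devices. Averaged Hessians of power costs were used by Gutiérrez and Montanari (2022). Integral bounds on the oscillation of quadratic transport maps appear in Carlier, Delalande and Mérigot (2025). Moment matching goes back to Lepski, Nemirovski and Spokoiny (1999), and was applied to Wasserstein distances by Liang (2019).

**Notation.** We write $c(z)=|z|^p$, $p'=p/(p-1)$ and $x=(x_1,x_\perp)$. The symbols $\wedge$ and $\vee$ denote minimum and maximum. The distance $W_\infty(P,Q)$ is the least $t$ for which some coupling moves no point farther than $t$. Constants in $\lesssim$ and $\asymp$ never depend on $n$.

## 2. Background on Optimal Transport

### 2.1. Potentials and Maps

Let $\Omega$ be a compact subset of $\mathbb R^d$, or $\mathbb T^d$. Put $\Omega^*=\Omega$ in the first case and $\Omega^*=\mathbb R^d$ in the second. A *conjugate pair* consists of continuous functions $\phi,\psi$ on $\mathbb R^d$, periodic if $\Omega=\mathbb T^d$, such that
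$$\phi(x)=\min_{y\in\Omega^*}\{c(x-y)-\psi(y)\},\qquad \psi(y)=\min_{x\in\Omega^*}\{c(x-y)-\phi(x)\}.\tag{1}$$
Its *reduced cost*
$$r(x,y)=c(x-y)-\phi(x)-\psi(y)$$
is nonnegative whenever $x$ or $y$ lies in $\Omega^*$.

By Kantorovich duality (Villani, 2009, Theorem 5.10), any $P,Q$ on $\Omega$ admit a conjugate pair with $W_p^p(P,Q)=\int\phi\,dP+\int\psi\,dQ$. We call it a *Kantorovich pair*. Optimal couplings are concentrated on $\{r=0\}$.

The function $\phi$ is locally Lipschitz. At a point of differentiability, any minimizer $y$ in (1) satisfies
$$\nabla\phi(x)=\nabla c(x-y).\tag{2}$$
The minimizer is therefore unique, and we denote it by $T_\phi(x)$. This defines a map almost everywhere on $\mathbb R^d$. It is the optimal map when $P$ has a density (Gangbo and McCann, 1996). On the torus, $T_\phi$ commutes with integer translations and $|x-T_\phi(x)|=d_{\mathbb T}(x,T_\phi(x))$.

### 2.2. The Hessian of the Cost

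The eigenvalues of $\nabla^2c(z)$ are $p|z|^{p-2}$ and $p(p-1)|z|^{p-2}$. Also, $\int_0^1|b+tz|^{p-2}dt\asymp(|b|+|z|)^{p-2}$ for $p>1$. Hence
$$\nabla c(a)-\nabla c(b)=\mathsf A\,(a-b),\tag{3}$$
where $\mathsf A$ is symmetric and all its eigenvalues are $\asymp_p(|b|+|a-b|)^{p-2}$.

Integrating (3) along the segment $[x,x']$ gives, for any conjugate pair,
$$\begin{aligned}\mathsf D(x,y;x',y')&:=r(x,y)+r(x',y')-r(x',y)-r(x,y')\\&\ =\langle\mathsf A'(x'-x),\,y-y'\rangle.\end{aligned}\tag{4}$$
Here $\mathsf A'$ is symmetric and its eigenvalues are all comparable to a number $m$. When the four points lie within bounded distance of each other,
$$1\lesssim m\lesssim|y-y'|^{p-2}\quad(p\le2),\qquad |y-y'|^{p-2}\lesssim m\lesssim1\quad(p\ge2).\tag{5}$$

## 3. Upper Bounds

### 3.1. A General Stability Bound

**Theorem 2.** *Let $p>1$, and let $P,Q$ have densities on $\Omega$ bounded above by $\gamma$. Let $\hat P,\hat Q$ be any distributions on $\Omega$, let $(\hat\phi,\hat\psi)$ be any Kantorovich pair for them, and set $\hat T=T_{\hat\phi}$. With $t=W_\infty(\hat P,P)\vee W_\infty(\hat Q,Q)$,*
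$$0\le W_p^p(P,Q)-\int\hat\phi\,dP-\int\hat\psi\,dQ\le C\,t^{p\wedge2},\tag{6}$$
$$\|\hat T-T_0\|_{L^1(P)}\le C\,t^{(p\wedge2)/(p\vee2)},\tag{7}$$
*where $C$ depends only on $p,d,\gamma,\Omega$.*

The proof is in Appendix A. In place of a curvature assumption, it uses the fact that every map $T_\phi$ has bounded variation, with a universal bound. The measures $\hat P$ and $\hat Q$ may be discrete, in which case $\hat T$ extends their optimal coupling to almost all of $\Omega$.

### 3.2. Upper Bounds for Plugin Estimators

When $\alpha=1$, let $\hat P,\hat Q$ be the empirical measures $P_n,Q_n$.

When $\alpha>1$, fix a kernel $\mathcal K$ whose Fourier transform is smooth, even, supported in the open unit ball, and equal to one near the origin. Choose an integer $j_n$ with $2^{j_n}\asymp n^{1/(2(\alpha-1)+d)}$. Let $\hat P$ have density $\mathcal K_{2^{-j_n}}\star P_n$ if this function is nonnegative, and let $\hat P$ be uniform otherwise. Define $\hat Q$ in the same way.

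**Corollary 3.** *Let $d\ge2$, $p>1$ and $\alpha\ge1$. Uniformly over $P,Q\in\mathcal F_\alpha$,*
$$\mathbb E\|\hat T-T_0\|_{L^1(P)}\lesssim(\log n)^{3/2}\,\varepsilon_n^{(p\wedge2)/(p\vee2)}.$$
*For $\alpha=1$, the same bound holds for the Euclidean cost on any bounded connected Lipschitz domain.*

## 4. Minimax Lower Bounds

**Theorem 4.** *Let $d\ge2$, $1<p<2$, $\alpha\ge1$ and $\eta>0$. For all large $n$,*
$$\mathcal R_n\gtrsim n^{-\frac{\max\{p\alpha/2,\ \alpha-1\}}{2(\alpha-1)+d}-\eta}.$$
*This holds even if $P$ is known to the estimator.*

Theorem 1 follows from Corollary 3 and Theorem 4. Taking $\alpha=1$ also gives the following, since a better exponent in (7) would let the empirical estimator beat Theorem 4.

**Corollary 5.** *For $\Omega=\mathbb T^d$, $d\ge2$ and $1<p<2$, the exponent $p/2$ in (7) cannot be increased.*

The proof of Theorem 4 is in Appendix B. An electrical analogy explains the construction, although the proof does not rely on it.

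By (3), moving additional mass through a region where the displacement is $v$ meets a resistance of order $|v|^{p-2}$. For $p<2$, regions where mass stays put are thus insulators, and regions where it moves are conductors.

Statistically invisible fluctuations of the density create displacements of size about $\varepsilon_n$. Inside an insulating layer they act as a battery, driving a current of order $\varepsilon_n$ per unit area across the layer. We fold the layer at scale $H$ until its area is nearly $1/H$, and collect the current with two self-similar conductors. A total current of about $\varepsilon_n/H$ then circulates around the torus. The conductors can carry it as long as $H\gg\varepsilon_n^{1-p/2}$, and this gives the rate $\varepsilon_n^{p/2}$.

## 5. Statistical Inference for Wasserstein Distances

Let $n$ be even, and split the indices into two halves. For each $i$, let $(\hat\phi^{(i)},\hat\psi^{(i)})$ be the Kantorovich pair for the estimators of Section 3.2, computed from the half which does not contain $i$. Let $\hat W$ and $\hat\sigma^2$ be the sample mean and variance of
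$$\hat\phi^{(i)}(X_i)+\hat\psi^{(i)}(Y_i),\qquad i=1,\dots,n.$$

**Corollary 6.** *Let $d\ge2$, $p>1$ and $P,Q\in\mathcal F_\alpha$, with Kantorovich pair $(\phi_0,\psi_0)$. If $2(p\wedge2)\alpha>2(\alpha-1)+d$, then*
$$\sqrt n\,\big(\hat W-W_p^p(P,Q)\big)\rightsquigarrow N(0,\sigma^2),\qquad\sigma^2=\operatorname{Var}_P[\phi_0]+\operatorname{Var}_Q[\psi_0].$$
*Moreover $\hat\sigma^2\to\sigma^2$ in probability, and $\sigma^2>0$ if $P\ne Q$.*

For $p\ge2$ the condition reads $2(\alpha+1)>d$, which is the condition of Manole et al. for the quadratic cost. For any $p>1$ and any $d$, it holds once $\alpha$ is large enough. The proof is in Appendix C.

## 6. Discussion

Plugin estimators remain nearly minimax optimal for $1<p<2$ and $\alpha\le2/(2-p)$, but the optimal rate is not the quadratic one.

Several questions remain open. Our exponents do not match when $\alpha>2/(2-p)$. In that range, Theorem 4 shows that the map is essentially at least as hard to estimate as the densities are in $L^1$. We do not know whether Corollary 3 is sharp for $p>2$, and we have not determined the factor $n^{o(1)}$. Finally, our lower bound uses a closed loop, which the torus provides, and we have not proved it on convex Euclidean domains.

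## Appendix A. Proofs of Upper Bounds

Fix a conjugate pair and write $T=T_\phi$. For $0<t\le1$, set
$$\omega_t(x)=t^{-d}\int_{B(x,3t)}|T(x')-T(x)|\,dx'.$$

**Lemma 7.** *We have $\int_\Omega\omega_t\le Ct$, with $C$ depending only on $p,d,\Omega$.*

*Proof.* Let $B$ be a ball containing the $4$-neighborhood of $\Omega$, or of $[0,1]^d$ in the periodic case. Let $\nu$ be a probability measure whose support is a fixed compact subset of $\Omega^*$ containing all minimizers in (1) for $x\in2B$. Define
$$\nu_x(dy)\propto e^{-(c(x-y)-\psi(y))/\epsilon}\,\nu(dy),\qquad T^\epsilon(x)=\int y\,\nu_x(dy).$$
The maps $T^\epsilon$ are $\mathcal C^1$ and uniformly bounded. As $\epsilon\to0$, they converge to $T$ at every point of $2B$ where the minimizer is unique. Differentiating,
$$\nabla T^\epsilon(x)=\frac1{2\epsilon}\iint(y-y')\otimes\big(\nabla c(x-y')-\nabla c(x-y)\big)\,\nu_x(dy)\,\nu_x(dy').$$
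By (3), the norm of the integrand is at most a constant times its trace. Thus $|\nabla T^\epsilon|\le C\operatorname{div}T^\epsilon$.

Integrating by parts against a fixed cutoff function gives $\int_B|\nabla T^\epsilon|\le C$. Therefore
$$\int_\Omega|T^\epsilon(x+z)-T^\epsilon(x)|\,dx\le C|z|\qquad\text{for }|z|\le3.$$
Let $\epsilon\to0$ and average over $z\in B(0,3t)$. ∎

**Lemma 8.** *There is $C_0$ such that the following holds for almost every $x\in\Omega$. Let $\hat x,y\in\Omega^*$ satisfy $|\hat x-x|\le t$ and $|\hat x-y|\le\operatorname{diam}\Omega$. If $|y-T(x)|>C_0\,\omega_t(x)$, then*
$$r(\hat x,y)\gtrsim t\,|y-T(x)|^{(p\vee2)-1}.$$

*Proof.* Write $y-T(x)=De$ with $|e|=1$, and fix a small $\epsilon_0=\epsilon_0(p)$. If $C_0$ is large, Markov's inequality gives a point $x'\in B(\hat x+te,\epsilon_0t)$ whose image $y'=T(x')$ satisfies $|y'-T(x)|\le\epsilon_0D$.

Since $r(x',y')=0$ and the other reduced costs in (4) are nonnegative,
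$$r(\hat x,y)\ge\mathsf D(\hat x,y;x',y')=\langle\mathsf A'(x'-\hat x),y-y'\rangle.$$
The two vectors are within $\epsilon_0t$ of $te$ and within $\epsilon_0D$ of $De$. As $\mathsf A'$ has bounded condition number, the right-hand side is $\gtrsim m\,tD$. Now apply (5). ∎

### A.1. Proof of Theorem 2

It suffices to treat an arbitrary upper bound $t\in(0,1]$ on the two $W_\infty$ distances. Let $r$ and $\omega_t$ refer to the pair $(\hat\phi,\hat\psi)$. The first inequality in (6) is weak duality.

Glue couplings to obtain $(X,\hat X,\hat Y,Y)$, with marginals $P,\hat P,\hat Q,Q$, such that
$$|X-\hat X|\le t,\qquad r(\hat X,\hat Y)=0,\qquad|\hat Y-Y|\le t.$$
On the torus we choose representatives in $\mathbb R^d$ with these properties.

Lemma 8 forces $|\hat Y-\hat T(X)|\le C_0\omega_t(X)$. By (4) and (5),
$$r(X,\hat Y)\le\mathsf D\big(X,\hat Y;\hat X,\hat T(X)\big)\lesssim t\,\omega_t(X)^{(p\wedge2)-1}.$$
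Since $P$ has a bounded density, Lemma 7 and Jensen's inequality give $\mathbb E\,r(X,\hat Y)\lesssim t^{p\wedge2}$. By symmetry, $\mathbb E\,r(\hat X,Y)\lesssim t^{p\wedge2}$. Moreover,
$$r(X,Y)=r(X,\hat Y)+r(\hat X,Y)+\mathsf D(X,Y;\hat X,\hat Y),$$
and the last term is $O(t^{p\wedge2})$. As $(X,Y)$ is a coupling of $P$ and $Q$,
$$\int r(x,T_0(x))\,dP=W_p^p(P,Q)-\int\hat\phi\,dP-\int\hat\psi\,dQ\le\mathbb E\,r(X,Y)\lesssim t^{p\wedge2}.$$
This proves (6).

Next apply Lemma 8 at a scale $u\le1$, with $\hat x=x$ and $y=T_0(x)$:
$$|T_0(x)-\hat T(x)|\lesssim\omega_u(x)+\big(r(x,T_0(x))/u\big)^{1/((p\vee2)-1)}.$$
Integrate against $P$, use Lemma 7 and Jensen's inequality, and take $u=t^{(p\wedge2)/(p\vee2)}$. This proves (7). ∎

### A.2. Proof of Corollary 3

The loss is bounded, so by Theorem 2 it suffices to show that
$$W_\infty(\hat P,P)\lesssim(\log n)^{3/2}\varepsilon_n\quad\text{with probability }1-O(n^{-2}).\tag{8}$$

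Suppose $\alpha=1$. García Trillos and Slepčev (2015, Theorem 1.1) consider densities bounded above and below on a bounded connected Lipschitz domain. They show that, with this probability, $W_\infty(P_n,P)$ is $O((\log n/n)^{1/d})$ for $d\ge3$ and $O((\log n)^{3/4}n^{-1/2})$ for $d=2$. Applying their result to the cube covers the torus.

Suppose $\alpha>1$. Let $\Pi_j$ denote convolution with $\mathcal K_{2^{-j}}-\mathcal K_{2^{1-j}}$, and let $f$ be the density of $P$. Then
$$\mathcal K_{2^{-j_n}}\star P_n-f=\sum_{1\le j\le j_n}\Pi_j(P_n-P)-\sum_{j>j_n}\Pi_jf.$$
Hölder regularity gives $\|\Pi_jf\|_\infty\lesssim2^{-j(\alpha-1)}$. Bernstein's inequality and a union bound over a grid of polynomial size give, with the required probability,
$$\|\Pi_j(P_n-P)\|_\infty\lesssim(2^{jd}\log n/n)^{1/2}\qquad\text{for all }j\le j_n.$$
On this event, the estimated density $\hat f$ is at least $1/(2\gamma)$ for large $n$.

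On the frequencies of $\Pi_j$, the operator $\nabla\Delta^{-1}$ has $L^\infty$ norm $O(2^{-j})$. Thus $w=\nabla\Delta^{-1}(\hat f-f)$ satisfies
$$\|w\|_\infty\lesssim\sum_{j\le j_n}2^{j(d/2-1)}\sqrt{\log n/n}+2^{-j_n\alpha}\lesssim(\log n)^{3/2}\varepsilon_n.$$
The densities $f_u=(1-u)f+u\hat f$ solve the continuity equation with velocity $-w/f_u$. The Benamou–Brenier bound (Santambrogio, 2015, Theorem 5.14) gives $W_q(\hat P,P)\le2\gamma\|w\|_\infty$ for every $1<q<\infty$. Letting $q\to\infty$ proves (8). ∎

## Appendix B. Proof of the Lower Bound

Throughout, $1<p<2$. Fix $\eta\in(0,1)$. We choose constants $\Gamma,k,K,\Lambda,\kappa$ in this order, with $\kappa$ small and the others large, and then let $n\to\infty$.

The letter $C$ denotes constants depending only on $p,d,\alpha,\Gamma$, and $C_\Lambda$ may also depend on $\Lambda$. Constants in $\lesssim$ and $\asymp$ may depend on all fixed parameters. Set
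$$s=\frac{\alpha(2-p)}2,\qquad h=n^{-\frac{1+\eta}{2(\alpha-1)+d}},\qquad\tau=\kappa h^\alpha.$$

### B.1. Explicit Optimal Maps

**Lemma 9.** *Let $v$ be a periodic $\mathcal C^1$ vector field whose Lipschitz constant is at most a small $\kappa_0(p)$. Suppose $\nabla c(v)=\nabla\Psi$ for a periodic function $\Psi$. Put $S=\mathrm{id}+v$, $\psi=-\Psi$ and $\phi\circ S=c(v)+\Psi$. Then, with constants depending only on $p$,*
$$r(Sy',y)\asymp\big(|v(y')|+|y-y'|\big)^{p-2}|y-y'|^2\qquad\text{for all }y,y'\in\mathbb R^d.$$
*Consequently $(\phi,\psi)$ is a conjugate pair, and $S^{-1}$ is optimal from $S_\#\nu$ to $\nu$ for every distribution $\nu$ on $\mathbb T^d$.*

*Proof.* We have $r(Sy',y')=0$ and
$$\nabla_yr(Sy',y)=\nabla c(v(y))-\nabla c(Sy'-y).$$
The two arguments differ by $(y-y')+v(y)-v(y')$, which is within $\kappa_0|y-y'|$ of $y-y'$. By (3),
$$\langle\nabla_yr(Sy',y),y-y'\rangle\asymp\big(|v(y')|+|y-y'|\big)^{p-2}|y-y'|^2.$$
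Integrate along the segment from $y'$ to $y$. ∎

### B.2. A Nearly Space-Filling Hypersurface

Let $\Gamma$ be an even integer with $\Gamma^\eta\ge2^d$. Divide $\mathsf Q=[-\frac12,\frac12]^d$ into $N=(\Gamma/2)^d$ equal cubes. Let $\mathsf Q_1,\dots,\mathsf Q_N$ be the concentric closed cubes of side $1/\Gamma$, with centers $z_i$.

Fix a smooth $\zeta:\mathbb R^{d-1}\to[0,1]$ which is compactly supported in $(-\frac12,\frac12)^{d-1}$, equals one on $[-\frac14,\frac14]^{d-1}$, and is such that $\zeta^{p'-1}$ is smooth. Put
$$J_0(x)=\zeta(x_\perp)^{p'-1}e_1,\qquad J^{(i)}(x)=N^{-1}\Gamma^{d-1}J_0(\Gamma(x-z_i)).$$

**Lemma 10.** *There are a smooth function $\rho_1$ and a smooth vector field $J_1$ on $\mathbb R^d$ such that:*

1. *$\nabla\rho_1$ never vanishes, $\operatorname{div}J_1=0$, and $|\rho_1|\le\frac12$ on $\mathsf Q$;*
2. *$\rho_1=x_1$ and $J_1=J_0$ outside a compact subset of the interior of $\mathsf Q$;*
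3. *$\rho_1=(x-z_i)_1$ and $J_1=J^{(i)}$ on $\mathsf Q_i$;*
4. *$|\rho_1|$ is bounded away from zero on $\operatorname{supp}J_1\setminus\bigcup_i\mathsf Q_i$.*

*Proof.* Enlarge the $\mathsf Q_i$ slightly, and move them in three stages. First shrink them about their centers. Then translate them, one at a time, to distinct points of the hyperplane $\{x_1=0\}$. Finally stretch them in the direction $e_1$ back to their original height. Since $d\ge2$, the boxes can be kept disjoint and interior to $\mathsf Q$ throughout.

The isotopy extension theorem (Hirsch, 1976, Chapter 8) realizes this motion by a diffeomorphism $\Theta$ which is the identity outside a compact subset of the interior of $\mathsf Q$. Let $\rho_1$ be the first coordinate of $\Theta$. It has the properties in 1–3, and equals $(x-z_i)_1$ on a neighborhood of $\mathsf Q_i$. The open sets
$$O^\pm=\Big\{x\in\mathsf Q^\circ\setminus\bigcup_i\mathsf Q_i:\ \pm\rho_1(x)>0\Big\}$$
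are connected, because $\Theta$ maps each of them onto a half-cube with finitely many disjoint boxes removed.

Let $J'=\xi_0J_0+\sum_i\xi_iJ^{(i)}$, where the $\xi$'s are smooth functions of $x_1$ chosen as follows. The function $\xi_0$ equals one for $|x_1|\ge\frac12-\epsilon$ and vanishes for $|x_1|\le\frac12-2\epsilon$. For $i\geq 1$, the function $\xi_i$ equals one within distance $\epsilon$ of the $x_1$-range of $\mathsf Q_i$, and vanishes beyond distance $2\epsilon$.

For small $\epsilon$, $\operatorname{div}J'$ is compactly supported in $O^+\cup O^-$. Its integral over each of these sets is zero, since each $J^{(i)}$ carries a fraction $1/N$ of the flux of $J_0$. On a connected open set, a smooth compactly supported function with integral zero is the divergence of a smooth compactly supported field (Lee, 2013, Theorem 17.30). Subtracting two such fields from $J'$ gives $J_1$. ∎

We need one further pattern, which steepens the last level. Choose an odd $\sigma\in\mathcal C_c^\infty(-\frac12,\frac12)$ with $\sigma(t)=t$ near zero, $t\sigma(t)\ge0$ and $\sigma'\ge-1/(2\Lambda)$. Set
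$$\rho_*(x)=x_1+\Lambda\,\zeta(x_\perp)\,\sigma(x_1).$$
Then $\partial_1\rho_*\ge\frac12$, and $|x_1|\le|\rho_*|\le\frac12$ on $\mathsf Q$.

Let $H_\ell=\Gamma^{-\ell}/2$. Choose $L$ so that
$$H:=H_L\asymp h^{(1-\eta)(s\wedge1)},\qquad\text{and put}\quad G=H/\log n.$$
Note that $h=o(G)$.

We now define $\rho:\mathbb T^d\to\mathbb R/\mathbb Z$ and a field $J$ on $\mathbb T^d$. Start from $\rho=x_1$ and $J=H_0^{1-d}J_0(x/H_0)$ on $[-\frac12,\frac12]^d$, and call $[-\frac14,\frac14]^d$ the cube of level $0$. For $\ell=0,\dots,L-1$, in each cube of level $\ell$ with center $z$, replace $\rho$ and $J$ by
$$H_\ell\,\rho_1\Big(\frac{x-z}{H_\ell}\Big)\qquad\text{and}\qquad N^{-\ell}H_\ell^{1-d}\,J_1\Big(\frac{x-z}{H_\ell}\Big).$$
The images of the $\mathsf Q_i$ are the cubes of level $\ell+1$. We call the cubes of level $L$ *leaves*. In each leaf, replace $\rho$ by $H\rho_*((x-z)/H)$.

By Lemma 10, $\rho$ and $J$ are smooth and $\operatorname{div}J=0$. Write $|\rho|$ for the distance from $\rho$ to $0$ in $\mathbb R/\mathbb Z$. Since $|\rho|\le H_\ell/2$ on cubes of level $\ell$,
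$$C_\Lambda^{-1}\le|\nabla\rho|\le C_\Lambda,\qquad|\nabla^j\rho|\le C_{\Lambda,j}\,(|\rho|+G)^{1-j}\quad(j\ge1).\tag{9}$$

The cubes of level $\ell$ have total volume $U_\ell=N^\ell H_\ell^d=2^{-d(\ell+1)}$. Put
$$U=U_L\gtrsim H^\eta,\qquad A=N^LH^{d-1}=U/H.$$
We record two facts.

* In a leaf, $AJ=J_0((x-z)/H)$. On the part of level $\ell<L$ outside level $\ell+1$, we have $|J|\le CH_\ell/U_\ell$, and $|\rho|\ge H_\ell/C$ on the support of $J$.
* The set $\{|\rho|\le3G\}$ has volume at most $CAG$. Indeed, since $\rho_1$ has no critical points, level $\ell$ contributes at most $CN^\ell H_\ell^{d-1}G$, and these terms grow geometrically.

We call $\{|\rho|\le2G\}$ the *gap*. For large $n$, $J$ vanishes on the part of the gap outside the leaves.

### B.3. The Distributions

**The source.** Fix the following profiles.

* $\beta:\mathbb R\to[0,1]$ is smooth and even, equals one on $[-2,2]$, and vanishes outside $[-3,3]$.
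* $\beta_1\ge0$ is a nonzero smooth function compactly supported in $(\frac14,\frac12)$.
* $\bar a$ is odd, $1$-periodic and smooth away from the integers. It equals $t^\alpha$ on $[0,\frac14]$, is positive on $(0,\frac12)$, and has $\bar a'(\frac12)\ne0$.

For $0\le\lambda\le K\tau$ and $|t|\le\frac12$, define
$$a_\lambda(t)=\kappa\,\bar a(t)\big(1-\beta(2t/G)\big)+\lambda\Lambda^{1-p'}\beta(t/G)-\kappa\,\mu(\lambda)\beta_1(t),$$
where $\mu(\lambda)$ is chosen so that $\int_{-1/2}^{1/2}|a_\lambda|^{p-2}a_\lambda=0$.

To see that this is possible, note that the first term alone gives integral zero, by oddness. The second term raises the integral by an amount which is absolutely continuous and nondecreasing in $\lambda$, and is at most $CG\lambda^{p-1}$. The third lowers it by a smooth function of $\mu$ with positive derivative at zero. Hence, for large $n$, $\mu$ is well defined, absolutely continuous and nondecreasing, with
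$$\mu(0)=0,\qquad\mu(K\tau)\lesssim G\tau^{p-1}.\tag{10}$$

Put
$$Z=|\nabla\rho|^{p'-2}\nabla\rho,\qquad v_\lambda=a_\lambda(\rho)Z,\qquad S_\lambda=\mathrm{id}+v_\lambda,$$
and let $P_\lambda$ be the image of Lebesgue measure under $S_\lambda$. Then $\nabla c(v_\lambda)=p|a_\lambda(\rho)|^{p-2}a_\lambda(\rho)\nabla\rho$. By the choice of $\mu$, this is the gradient of a periodic function.

Since $Kh^\alpha=o(G^\alpha)$, (9) gives, for large $n$,
$$|\nabla^jv_\lambda|\le C_{\Lambda,j}\,\kappa\,(|\rho|+G)^{\alpha-j}\qquad(j\ge0).$$
These bounds imply $\|v_\lambda\|_{\mathcal C^\alpha}\le C_\Lambda\kappa$. Indeed, for points closer than a small multiple of $|\rho|+G$, use $j=\lfloor\alpha\rfloor+1$; for other pairs, use $j=\lfloor\alpha\rfloor$ and the fact that $\rho$ is Lipschitz.

For small $\kappa$, Lemma 9 therefore applies to $v_\lambda$, and $P_\lambda\in\mathcal F_\alpha$. We also have
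$$|v_\lambda|\gtrsim|\bar a(\rho)|\quad\text{outside the gap}.\tag{11}$$

**The target.** In a leaf with center $z$, consider the box
$$|(x-z)_1|\le G/(1+\Lambda),\qquad|(x-z)_\perp|_\infty\le H/4.$$
On this box, $v_\lambda=\lambda(1+1/\Lambda)^{p'-1}e_1$. Pack these boxes with disjoint cubes of side $h$, called *cells*, with centers $w_1,\dots,w_{N_c}$. Their total volume is comparable to $V:=AG/\Lambda$, with constants depending only on $d$. Set
$$\mathcal E=V\tau^p.$$

Let $b(y)=b_0(|y|)y/|y|$ be a nonzero smooth radial field supported in $\frac14<|y|<\frac12$. For $\theta\in[0,1]^{N_c}$, let $Q_\theta$ have density
$$g_\theta(y)=1+\sum_j\theta_j\frac\tau h\,(\operatorname{div}b)\Big(\frac{y-w_j}h\Big).$$
For small $\kappa$, $Q_\theta\in\mathcal F_\alpha$.

In cell $j$, consider the radial map about $w_j$ given by
$$R\mapsto R\,\big(1+d\,\theta_j\tau\, b_0(R/h)/R\big)^{1/d}.$$
It maps the cell onto itself and sends $Q_\theta$ to Lebesgue measure. Call the resulting displacement field $v^\theta$. It has Lipschitz constant at most $C\kappa$, and
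$$v^\theta(y)=\theta_j\tau\,b\big((y-w_j)/h\big)\,(1+O(\kappa))\quad\text{in cell }j.\tag{12}$$
Being radial in each cell, $\nabla c(v^\theta)$ is the gradient of a function supported in the cells.

**The priors.** Choose $k$ with $\eta(k+1)/2\ge d+\alpha+1$. The functions $1,t,\dots,t^k,t^p$ are linearly independent on $[0,1]$. Hence there are finitely supported probability measures $\nu_0,\nu_1$ on $[0,1]$ with the same first $k$ moments, and with
$$\delta_0:=\int t^p\,d(\nu_0-\nu_1)>0.$$
Let $\mathbb E_i$ denote expectation over $\theta\sim\nu_i^{\otimes N_c}$. Let $\mathrm{TV}$ be the total variation distance between the two mixtures $\mathbb E_iQ_\theta^{\otimes n}$.

**Lemma 11.** *We have $\mathrm{TV}\lesssim h^{\alpha+1}$.*

*Proof.* Each cell has mass $h^d$ for every $\theta$. The allocation of observations to cells thus has the same law under both mixtures, and given this allocation the cells are independent.

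Within cell $j$, the density relative to the uniform law is $1+\theta_ju$, where $u$ has mean zero and $|u|\le h^{\alpha-1}$ for small $\kappa$. If the cell holds $n_j$ points, the difference of the two mixture densities is
$$\sum_{I\subseteq[n_j],\ |I|>k}\Big(\int t^{|I|}\,d(\nu_0-\nu_1)\Big)\prod_{i\in I}u(Y_i).$$
The terms are orthogonal, so the squared $L^2$ norm is at most $\sum_{l>k}\binom{n_j}lh^{2(\alpha-1)l}$.

Now $\mathbb E\binom{n_j}l\le(nh^d)^l/l!$ and $nh^{d+2(\alpha-1)}=n^{-\eta}$. Summing over cells gives $\mathrm{TV}\lesssim h^{-d}n^{-\eta(k+1)/2}$. The claim follows because $h\ge1/n$. ∎

### B.4. The Cost at the Two Ends of the Path

Define
$$\mathcal X(\lambda,\theta)=W_p^p(P_\lambda,Q_\theta)-W_p^p(P_\lambda,Q_0),$$
where $Q_0$ is the uniform law. Let $T_{\lambda,\theta}$ be the optimal map from $P_\lambda$ to $Q_\theta$, with potential $\phi_{\lambda,\theta}$. For $\theta=0$ we take the pair given by Lemma 9, and write $\psi_\lambda$ and $r_\lambda$ for its second potential and its reduced cost. Set
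$$\delta(y)=T_{\lambda,\theta}(S_\lambda y)-y,\qquad\Xi(y)=\nabla(\phi_{\lambda,\theta}-\phi_{\lambda,0})(S_\lambda y).$$
By (2), $\Xi=\nabla c(v_\lambda-\delta)-\nabla c(v_\lambda)$ almost everywhere.

**Lemma 12.** *For all $\lambda$ and $\theta$,*
$$\int(|v_\lambda|+|\delta|)^{p-2}|\delta|^2+\int|\Xi|^{p'}+\int|v_\lambda|^{2-p}|\Xi|^2\le C\mathcal E.\tag{13}$$
*Moreover, if $K$ is large and $\kappa$ is small, then*
$$(\mathbb E_0-\mathbb E_1)\big[\mathcal X(0,\theta)-\mathcal X(K\tau,\theta)\big]\ge\delta_0\mathcal E/C.\tag{14}$$

*Proof.* Let
$$\mathcal Y(\lambda,\theta)=\int r_\lambda(x,T_{\lambda,\theta}(x))\,dP_\lambda=\mathcal X(\lambda,\theta)-\int\psi_\lambda(g_\theta-1).$$
Since $T_{\lambda,\theta}$ is optimal, we may bound $\mathcal Y$ using the coupling $(S_\lambda(Y+v^\theta(Y)),Y)$ with $Y\sim Q_\theta$. By Lemma 9,
$$0\le\mathcal Y(\lambda,\theta)\le C\int_{\text{cells}}(\lambda+|v^\theta|)^{p-2}|v^\theta|^2.$$
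By (12), this is at most $C\mathcal E$ for every $\lambda$, and at most $CK^{p-2}\mathcal E$ at $\lambda=K\tau$.

By Lemma 9 again, the first integral in (13) is at most $C\mathcal Y$. By (3), $|\Xi|\le C(|v_\lambda|+|\delta|)^{p-2}|\delta|$. Since $p'>2$, the other two integrands in (13) are at most a constant times the first. This proves (13).

At $\lambda=0$, the field $v_0$ vanishes on the cells. Thus $\mathrm{id}+v_0+v^\theta$ sends $Q_\theta$ to $P_0$, and Lemma 9 shows that it is optimal. By (12),
$$\mathcal X(0,\theta)=\int|v^\theta|^pg_\theta=\|b\|_{L^p}^p\,\tau^ph^d\sum_j\theta_j^p\,(1+O(\kappa)).$$
Hence $(\mathbb E_0-\mathbb E_1)\mathcal X(0,\theta)\ge(\delta_0/C-C\kappa)\mathcal E$.

The term $\int\psi_\lambda(g_\theta-1)$ is linear in $\theta$, so it has the same mean under both priors. Therefore $|(\mathbb E_0-\mathbb E_1)\mathcal X(K\tau,\theta)|\le CK^{p-2}\mathcal E$. As $p<2$, (14) follows. ∎

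### B.5. The Derivative of the Cost

The next lemma shows that, up to a small error, the variation of $\mathcal X$ can be read off from the optimal map far from the cells.

**Lemma 13.** *The function $\lambda\mapsto\mathcal X(\lambda,\theta)$ is absolutely continuous. For almost every $\lambda$,*
$$\Big|\partial_\lambda\mathcal X+\kappa\mu'(\lambda)\int\beta_1(\rho)\,\Xi_1\Big|\le\big(C\Lambda^{-1/p}+C_\Lambda\kappa+o(1)\big)\frac{\mathcal E}\tau,$$
*where $\Xi_1$ is the first coordinate of $\Xi$ and the term $o(1)$ is uniform in $\lambda,\theta$.*

*Proof.* The cost is Lipschitz in $v_\lambda$ for the uniform norm, which gives absolute continuity. By duality,
$$W_p^p(P_{\lambda'},Q_\theta)-W_p^p(P_\lambda,Q_\theta)\ge\int\big(\phi_{\lambda,\theta}\circ S_{\lambda'}-\phi_{\lambda,\theta}\circ S_\lambda\big),$$
with equality at $\lambda'=\lambda$. The two sides therefore have the same derivative at $\lambda$ whenever both are differentiable. Subtracting the same identity for $\theta=0$ gives, for almost every $\lambda$,
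$$\partial_\lambda\mathcal X=\int\Xi\cdot\partial_\lambda v_\lambda,\qquad\partial_\lambda v_\lambda=\Lambda^{1-p'}\beta(\rho/G)Z-\kappa\mu'(\lambda)\beta_1(\rho)e_1.$$
Here we used that $Z=e_1$ wherever $\beta_1(\rho)\ne0$.

The field $(\nabla S_\lambda)^\top\Xi$ is the gradient of the periodic Lipschitz function $(\phi_{\lambda,\theta}-\phi_{\lambda,0})\circ S_\lambda$. Since $\operatorname{div}J=0$, it follows that $\int\Xi\cdot(\nabla S_\lambda)J=0$. The quantity to be bounded is therefore $|\int\Xi\cdot E|$, where
$$E=\Lambda^{1-p'}\beta(\rho/G)Z-A\,(I+\nabla v_\lambda)J.$$

**Step 1: Inside the gap.** Here $\beta(\rho/G)=1$. Outside the leaves, $J=0$ and $|Z|\le C$. This part contributes at most $C\Lambda^{-p'}AG=C\Lambda^{1-p'}V$ to $\int|E|^p$.

Inside a leaf, since $G/H\to0$, the gap has thickness $4G/(1+\Lambda\zeta)$ and
$$Z=(1+\Lambda\zeta)^{p'-1}e_1+o(1),\qquad AJ=\zeta^{p'-1}e_1,$$
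where $\zeta$ is evaluated in the rescaled coordinates of the leaf. Hence
$$|\Lambda^{1-p'}Z-AJ|\le C\Lambda^{-1}(\zeta+1/\Lambda)^{p'-2}+o(1).$$
Note that $(p'-2)p=p'-p$. Integrating the $p$-th power over the gap in all leaves gives at most
$$CV\Big(\Lambda^{-p}\sup(\zeta+1/\Lambda)^{p'-p-1}+o(1)\Big)\le CV\big(\Lambda^{-p}+\Lambda^{1-p'}+o(1)\big).$$
Finally, $|\nabla v_\lambda|\le C_\Lambda\kappa$ and $\int_{\rm gap}|AJ|^p\le CV$. As $p>1$ and $p'>2$, we obtain
$$\|E\|_{L^p(\rm gap)}\le\big(C\Lambda^{-1/p}+C_\Lambda\kappa+o(1)\big)V^{1/p}.$$
Hölder's inequality and (13) now give the claimed bound for this part, because $\mathcal E^{1/p'}V^{1/p}=\mathcal E/\tau$.

**Step 2: Outside the gap.** By the Cauchy–Schwarz inequality and (13), this part is at most $C(\mathcal E\,\mathcal I)^{1/2}$, where
$$\mathcal I=\int_{|\rho|>2G}|v_\lambda|^{p-2}|E|^2.$$
We bound $\mathcal I$ using (11) and the two facts recorded in Section B.2.

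* The leaves and the set $\{|\rho|\le3G\}$ have volume $\lesssim U$. On them $|E|\lesssim1$ and $|v_\lambda|^{p-2}\lesssim G^{-2s}$. They contribute $\lesssim UG^{-2s}$.
* On the rest of level $\ell<L$ outside level $\ell+1$, we have $|E|\lesssim AH_\ell/U_\ell$, and $|v_\lambda|\gtrsim H_\ell^\alpha$ on the support of $E$. This contributes $\lesssim A^2H_\ell^{2-2s}/U_\ell\le UH^{-2}H_\ell^{2-2s}$.
* In the remaining region, outside the cube of level $0$, $E$ is supported where $\frac14\le|x_1|\le\frac12$, and $|E|\lesssim A$. The simple zero of $\bar a$ at $\frac12$ gives an integrable singularity, since $p>1$. This contributes $\lesssim A^2\le UH^{-2}$.

There are $O(\log n)$ levels, so $\mathcal I\lesssim(\log n)^CUH^{-2(s\vee1)}$. Now $V=U/(\Lambda\log n)$, $\tau^{2-p}\asymp h^{2s}$ and $H^{s\vee1}\asymp h^{(1-\eta)s}$. Therefore
$$\frac{\tau^2\mathcal I}{\mathcal E}=\frac{\tau^{2-p}\,\mathcal I}V\lesssim(\log n)^Ch^{2\eta s}\to0.$$
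This says that $(\mathcal E\,\mathcal I)^{1/2}=o(\mathcal E/\tau)$. ∎

### B.6. Proof of Theorem 4

Fix $K$ as in Lemma 12. Choose $\Lambda$ large and then $\kappa$ small, so that for large $n$ the error in Lemma 13, integrated over $[0,K\tau]$ and summed over the two priors, is at most half of the right-hand side of (14). Then
$$\mathcal E\lesssim\int_0^{K\tau}\mu'(\lambda)\,\Big|(\mathbb E_0-\mathbb E_1)\int\beta_1(\rho)\,\Xi_1\Big|\,d\lambda.\tag{15}$$

On the support of $\beta_1(\rho)$ we have $c_1\le|v_\lambda|\le\frac18$, for some $c_1>0$ independent of $n$ and $\lambda$. Let $\chi$ be a Lipschitz function on $\mathbb T^d$ which agrees with $\partial_1c$ on $\{c_1/2\le|z|\le\frac14\}$. For a map $T$, define
$$\Phi_\lambda(T)=\int\beta_1(\rho(y))\,\chi\big(S_\lambda y-T(S_\lambda y)\big)\,dy.$$
This functional is bounded, and it is Lipschitz for the loss $\int d_{\mathbb T}(T,T')\,dP_\lambda$.

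By (13), the set $\{|\delta|>c_1/2\}$ has measure $\lesssim\mathcal E$. Off this set, $\Xi_1=\chi(v_\lambda-\delta)-\chi(v_\lambda)$ on the support of $\beta_1(\rho)$. Hence
$$\int\beta_1(\rho)\,\Xi_1=\Phi_\lambda(T_{\lambda,\theta})-\Phi_\lambda(T_{\lambda,0})+O(\mathcal E).$$

Let $\hat T$ be any estimator, possibly depending on $P$, whose risk is at most $\mathcal R$ for all $P,Q\in\mathcal F_\alpha$. Under each prior, the mean of $\Phi_\lambda(T_{\lambda,\theta})$ is within $O(\mathcal R)$ of the mean of $\Phi_\lambda(\hat T)$. The means of $\Phi_\lambda(\hat T)$ under the two priors differ by $O(\mathrm{TV})$, because the sample from $P_\lambda$ has the same law under both. Thus (15) and (10) give
$$\mathcal E\lesssim G\tau^{p-1}\,(\mathcal R+\mathrm{TV}+\mathcal E).$$

We have $\mathcal E/(G\tau^{p-1})\asymp A\tau$. Both $\mathcal E$ and, by Lemma 11, $\mathrm{TV}$ are $o(A\tau)$. It follows that
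$$\mathcal R\gtrsim A\tau=\frac{U\tau}H\gtrsim H^{\eta-1}h^\alpha\gtrsim h^{\alpha-(s\wedge1)+2\eta}.$$
Finally, $\alpha-(s\wedge1)=\max\{p\alpha/2,\alpha-1\}$. Substituting the value of $h$, and recalling that $\eta$ is arbitrary, proves the theorem. ∎

## Appendix C. Proof of the Central Limit Theorem

Condition on one half of the data, and let $(\hat\phi,\hat\psi)$ be the pair computed from it. By (6), (8) and the assumption on $\alpha$,
$$\int\hat\phi\,dP+\int\hat\psi\,dQ-W_p^p(P,Q)=O_{\mathbb P}\big((\log n)^3\varepsilon_n^{p\wedge2}\big)=o_{\mathbb P}(n^{-1/2}).$$

By (2), (7) and the lower bound on the densities, $\nabla\hat\phi\to\nabla\phi_0$ in $L^1(\mathbb T^d)$, in probability. By symmetry, the same holds for $\nabla\hat\psi$. All potentials are uniformly Lipschitz, so the Poincaré inequality gives
$$\operatorname{Var}_P[\hat\phi-\phi_0]+\operatorname{Var}_Q[\hat\psi-\psi_0]\to0\quad\text{in probability}.$$

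Chebyshev's inequality, applied conditionally to the other half of the data, now yields
$$\hat W=\frac1n\sum_{i=1}^n\big(\phi_0(X_i)+\psi_0(Y_i)\big)+o_{\mathbb P}(n^{-1/2}).$$
The limit law follows from the classical central limit theorem. The same two estimates show that the summands defining $\hat W$ approach $\phi_0(X_i)+\psi_0(Y_i)$ in empirical mean square, so $\hat\sigma^2\to\sigma^2$.

If $\sigma^2=0$, then $\phi_0$ is constant. By (2), $T_0$ is then the identity, and $P=Q$. ∎
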